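\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,stmaryrd,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{setup}[theorem]{Setup}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Cone}{\mathrm{Cone}}
\newcommand{\CO}{\mathcal{CO}}
\newcommand{\MI}{\mathrm{MI}}

\title[Correspondences and generation of Fukaya categories]{Moment-level correspondences and generation of Fukaya categories of Fano complete intersections}
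\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the diagonal of every Fano complete intersection in a projective space or a Grassmannian is split-generated by products of generalized Lagrangians. The same holds for Fano quiver moduli and other linear quotients, and for their Fano complete intersections by hypersurfaces proportional to the canonical class. The extended Fukaya category of each of these varieties is therefore smooth and proper, has a finite geometric set of split-generators, and has Hochschild cohomology equal to quantum cohomology.

The proof carries resolutions of the diagonal along moment-level correspondences. Its main step concerns the circle bundle around a Fano hypersurface. We show that its Floer cohomology, with a polynomial variable recording intersections with the hypersurface, is the quantum cohomology of the hypersurface. Nonzero values of the variable are governed by the ambient manifold, and the value zero by the affine complement.
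\end{abstract}

\maketitle

\section{Introduction}

Let $Y$ be a symplectic manifold with a Hamiltonian action of a compact connected Lie group $G$ and moment map $\mu$. If $G$ acts freely on $\mu^{-1}(0)$, this level set is a Lagrangian correspondence between $Y$ and the quotient $Y\sslash G=\mu^{-1}(0)/G$.

For a torus, Teleman \cite{Teleman} predicted that the mirror of $Y$ maps to the dual torus, and that the mirror of the quotient is a fiber. He made a parallel prediction for nonabelian groups. Lau, Leung and Li \cite{LLL} proved a local form of the abelian prediction. Under unobstructedness hypotheses, they use the correspondence to compare the disc potential and Floer cohomology of an invariant Lagrangian with those of its quotient.

Such a comparison concerns one Lagrangian at a time. To draw conclusions about a whole mirror, one must know that the Lagrangians at hand generate the Fukaya category. This is an instance of an expectation going back to Kontsevich \cite{Kontsevich}.

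\begin{conjecture}\label{conj}
The Fukaya category of a Fano manifold $X$ is split-generated by finitely many objects, it is homologically smooth, and its Hochschild cohomology is $QH^*(X)$.
\end{conjecture}

Pomerleano and Teleman \cite{PT} name the absence of such a result as one obstacle to a categorical theory of reduction. The main known families are toric Fano manifolds \cite{EL} and Fano hypersurfaces in projective space \cite{Sheridan}.

We prove the conjecture for a much larger class, in the \emph{extended} Fukaya category $\cF^\#(X)$ of Ma'u, Wehrheim and Woodward \cite{MWW}. An object of this category is a Lagrangian in some manifold followed by a chain of correspondences ending in $X$. We let a chain start with a conical Lagrangian in a Liouville manifold. The usual monotone Fukaya category is a full subcategory. We call $X$ \emph{non-degenerate} if its diagonal $\Delta_X$ is split-generated by products of such objects.

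\begin{theorem}\label{main}
Let $V$ be a unitary representation of $G$, with moment map shifted to the anticanonical level. Assume that a maximal torus $T\subset G$ has proper moment map and acts freely on its zero level, and that $V\sslash G$ is nonempty. Let $X\subset V\sslash G$ be a smooth complete intersection, of positive dimension, of $m\geq0$ very ample hypersurfaces $H_j$ with
\[
[H_j]=\kappa_j\,c_1(V\sslash G),\qquad \kappa_1+\dots+\kappa_m<1 .
\]
Then $X$ is non-degenerate. In particular, over $\C$:
\begin{enumerate}
\item $\cF^\#(X)$ is split-generated by finitely many objects;
\item $\cF^\#(X)$ is homologically smooth and proper;
\item $QH^*(X)\cong HH^*(\cF^\#(X))$.
\end{enumerate}
\end{theorem}

The generators are of two kinds. The first come from the monotone fiber of the toric manifold $V\sslash T$. The second come from cocore discs in the complements of the successive hypersurfaces. They are listed in Subsection \ref{proofmain}.

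\begin{example}
Projective spaces and Grassmannians satisfy the hypothesis on $V$ and have Picard rank one. So the theorem covers \emph{all} their smooth Fano complete intersections. Among threefolds, these include the intersections of type $(2,3)$ and $(2,2,2)$, the ordinary Gushel--Mukai threefolds, and the linear sections $V_5\subset Gr(2,5)$ and $V_{14}\subset Gr(2,6)$. The hypothesis also holds for flag manifolds of type $A$ and for the Fano quiver moduli of \cite{FRS}.
\end{example}

\begin{example}\label{quadric}
Let $Q\subset\bP^{n+1}$ be a quadric, $n\geq2$. Quantum multiplication by the hyperplane class has $n$ nonzero eigenvalues and the eigenvalue zero. Our proof obtains the nonzero eigenvalues from the Clifford torus of $\bP^{n+1}$. It obtains the eigenvalue zero from a cotangent fiber of $\bP^{n+1}\setminus Q\cong T^*\R\bP^{n+1}$, whose boundary projects to the Lagrangian sphere in $Q$. Thus the ambient manifold alone does not suffice.
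\end{example}

Theorem \ref{main} follows from three general statements. For a correspondence $\Lambda$ from $M$ to $X$, let $P_\Lambda$ be the composite $\Lambda\circ\Lambda^t$, regarded as a generalized Lagrangian in $X^-\times X$.

\begin{theorem}[Theorems \ref{torus}, \ref{nonabelian} and \ref{hypersurface}, simplified form]\label{three}
All closed manifolds below are monotone and simply connected.
\begin{enumerate}
\item Let a torus $T$ act on $Y$, freely on the monotone moment level. Let $\Pi_\xi$ be that level, viewed as a correspondence from $Y\sslash T$ to $Y$ with holonomy $\xi$ along the orbits. Then finitely many of the $P_{\Pi_\xi}$ split-generate $\Delta_Y$.
\item Let $\Lambda=\mu^{-1}(0)/T$ be the correspondence from $Y\sslash T$ to $Y\sslash G$, where $T\subset G$ is a maximal torus. Then $\Delta_{Y\sslash G}$ is a direct summand of $P_\Lambda$.
\item Let $D$ be a smooth hypersurface in a Fano manifold $Y$, with $[D]=\kappa\,c_1(Y)$ and $0<\kappa<1$. A circle bundle over $D$ defines correspondences $\Gamma_y$ with target $D$, for all $y\in\C$. The source is $Y$ with a $B$-field when $y\neq0$, and $Y\setminus D$ when $y=0$. Finitely many of the $P_{\Gamma_y}$ split-generate $\Delta_D$.
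\end{enumerate}
\end{theorem}

Parts (1) and (2) give the generation statements suggested by Teleman's predictions. Every object of $\cF^\#(Y)$ is split-generated by lifts from $Y\sslash T$, and every object of $\cF^\#(Y\sslash G)$ is a summand of one coming from $Y\sslash T$.

Part (3) is the heart of the paper. The circle bundle is a moment level for the rotation of the normal directions, and $y$ is the coordinate on the dual torus of this local action. Positivity of intersections lets us add the point $y=0$ to that torus. We prove that
\[
QH^*(D)\cong HF^*(\Gamma,\Gamma;\C[y]).
\]
So each summand of $QH^*(D)$ lies over some $y\in\C$, and Poincar\'e duality turns this into a statement about the diagonal. At $y=0$ no hypothesis is needed on the source, because the diagonal of a Weinstein manifold is always generated by products of cocores.

\begin{remark}
Our results concern the extended category of a monotone manifold. We do not prove that embedded Lagrangians generate. Fukaya's composition theorem \cite{Fukaya}, in the weakly unobstructed form of \cite{LLL}, suggests that our generators are represented by immersed Lagrangians with bounding cochains, but we do not compare the two frameworks. Nor do we prove the equivalence with homotopy fixed points conjectured in \cite{PT}.
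\end{remark}

\subsection*{Relation to other works}
Resolutions of the diagonal were used to prove generation by Abouzaid and Smith \cite{AS}. Evans and Lekili \cite{EL} produced them from the moment correspondence when the quotient is a point. Our proof of Theorem \ref{three}(1) is their argument, applied to a general torus quotient. Other cases of generation include intersections of two quadrics \cite{ISmith} and certain Grassmannians \cite{Castronovo}. Those papers and \cite{Sheridan} work with embedded or explicit immersed Lagrangians, and identify the resulting categories as well.

The flag bundle in Theorem \ref{three}(2) comes from Martin's work on cohomology \cite{Martin}. Schm\"aschke \cite{Schm} studied its Floer cohomology, including a quantum Leray--Hirsch theorem, in order to compare quantum cohomology rings. We use it to split off the diagonal.

Gysin sequences in Floer theory are due to Perutz \cite{Perutz} and to Biran and Khanevsky \cite{BK}. Proposition \ref{gysin} is a version with a polynomial parameter. The idea of detecting generation by a closed--open map with coefficients in a group ring is due to J.~Smith \cite{JSmith}. To our knowledge, Theorem \ref{main} and the generation statements in Theorem \ref{three}(2) and (3) are new.

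Section \ref{sec:floer} states the results from Floer theory that we use. Section \ref{sec:diag} contains the categorical lemmas. Section \ref{sec:quot} treats quotients. Section \ref{sec:hyp} treats hypersurfaces and completes the proof of Theorem \ref{main}.

\section{Floer theory of monotone Lagrangian correspondences}\label{sec:floer}

In this section, we fix conventions and recall quilted Floer theory, its wrapped version, and the pearl complex. Categories are $\C$-linear and $\Z/2$-graded.

\subsection{Branes}
A \emph{monotone manifold} is a closed simply connected symplectic manifold $(M,\omega)$ with $[\omega]=c_1(M)$. A \emph{twisting} of $M$ is a pair $(B,b)$, where $B$ is a closed complex $2$-form and $b\in H^2(M;\Z/2)$. We put $\tau_t=(t\omega,0)$ for $t\in\C$. Theorem \ref{main} is stated for $\tau_0$, and we will prove it for every $\tau_t$.

A \emph{brane} in $M$ is a closed oriented Lagrangian $L$ with $\omega(\beta)=\MI(\beta)/2$ for all $\beta\in\pi_2(M,L)$, where $\MI$ is the Maslov index. It carries a relative spin structure with background $b$, and a line bundle with a connection whose curvature cancels $B|_L$. A curve $u$ is counted with the weight
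\[
\exp\Big(\int u^*B\Big)\,\mathrm{hol}(\partial u).
\]
The weighted count of Maslov two discs through a point is the \emph{potential} of $L$. Adding an exact form to $B$ gives an equivalent theory.

We write $M^-$ for $(M,-\omega)$ with the twisting $(-B,b+w_2(M))$. The diagonal $\Delta_M$ is then a brane in $M^-\times M$. A brane $L$ in $M$ gives a brane $\overline L$ in $M^-$ with the opposite potential. A \emph{correspondence} from $M$ to $X$ is a brane in $M^-\times X$.

We also use Liouville manifolds with finite fundamental group, torsion first Chern class and exact $B$. In them we allow exact conical Lagrangians. Correspondences are always compact.

\subsection{Extended Fukaya categories}
A \emph{generalized brane} in a monotone manifold $X$ is a sequence $(L_0,L_1,\dots,L_r)$. Here $L_0$ is a brane in $M_0$, each $L_i$ is a correspondence from $M_{i-1}$ to $M_i$, and $M_r=X$. The $M_i$ are monotone, except that $M_0$ may be Liouville, with $L_0$ conical. The potential of the sequence is the sum of the potentials.

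Two sequences $L,L'$ of the same type have an entrywise product $\overline L\times L'$, a generalized brane in $X^-\times X$. We call such an object a \emph{product} when its potential is zero. For a correspondence $\Lambda$ from $M$ to $X$, put
\[
P_\Lambda=(\Delta_M,\ \overline\Lambda\times\Lambda).
\]

\begin{theorem}[\cite{WW1,WW2,MWW,AS}]\label{quilts}\leavevmode
\begin{itemize}
\item[(Q1)] Generalized branes in $X$ of a given potential form a proper $A_\infty$ category. Let $\cF^\#(X)$ be the union of these categories, and $\cD(X)$ its split-closed derived category. In $\cD(X^-\times X)$ we have $\Hom^*(\Delta_X,\Delta_X)=QH^*(X)$. For each generalized brane $K$ of potential zero, composition followed by integration over $X$ is a perfect pairing
\[
\Hom^*(K,\Delta_X)\otimes\Hom^*(\Delta_X,K)\to\C .
\]
\item[(Q2)] Appending a correspondence $\Lambda$ from $M$ to $X$ defines an exact functor $\Phi_\Lambda:\cD(M)\to\cD(X)$. If the geometric composition $\Lambda\circ L$ is transverse and embedded, then $(L,\Lambda)\cong\Lambda\circ L$.
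\item[(Q3)] Unfolding quilts along the diagonals gives
\[
\Hom^*(\Delta_X,P_\Lambda)\cong HF^*(\Lambda,\Lambda).
\]
Composition with $x\in QH^*(X)$ becomes multiplication by $\CO(1\otimes x)$, where $\CO$ is the closed--open map of $\Lambda\subset M^-\times X$.
\item[(Q4)] There is an exact functor from the potential zero part of $\cD(X^-\times X)$ to $\cF^\#(X)$-bimodules. It sends $\Delta_X$ to the diagonal bimodule, $P_\Lambda$ to the bimodule of $\Phi_\Lambda\Phi_{\Lambda^t}$ when $M$ is closed, and $\overline L\times L'$ to the tensor product of the two Yoneda modules. It is fully faithful on products.
\end{itemize}
\end{theorem}

These references work without $B$-fields. A $B$-field does not change the moduli spaces. It only changes the weights, which remain constant in families and multiplicative under gluing. For nonzero potentials see \cite{Sheridan,EL}. A patch mapping to a Liouville manifold has one side on a compact seam and the other on a conical Lagrangian, so the maximum principle gives compactness, as in \cite{EL}.

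\subsection{Wrapped categories}
Let $\cW(W)$ be the wrapped Fukaya category of a Liouville manifold $W$.

\begin{theorem}\label{wrapped}\leavevmode
\begin{itemize}
\item[(W1)] \cite{EL} A compact correspondence $C$ from $W$ to $X$ defines an exact functor from the derived category of $\cW(W)$ to $\cD(X)$, sending $A$ to $(A,C)$. This also holds for the moment correspondence of a Hamiltonian torus action, whose source is $T^*T$, with the moment map normalized as in Setup \ref{ham}.
\item[(W2)] \cite{CDGG,GPS} If $W$ is Weinstein, with properly embedded cocores, then the cocores generate $\cW(W)$.
\item[(W3)] \cite{Abouzaid} For a torus $T$ of rank $r$, the split-closed derived category of $\cW(T^*T)$ is $\mathrm{Perf}\,\C[z_1^{\pm1},\dots,z_r^{\pm1}]$. A cotangent fiber is the free module. The zero sections with rank one local systems are the one-dimensional modules.
\end{itemize}
\end{theorem}

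\subsection{The pearl complex}
Let $L$ be a brane in a monotone manifold $N$, and fix a generic almost complex structure. Let $R$ be a polynomial ring on variables of degree two. Suppose each class $\beta$ of holomorphic discs or spheres is assigned a monomial $z^\beta\in R$ of degree $\MI(\beta)$, multiplicatively in $\beta$. The pearl complex $C(L;R)$ is the Morse complex of $L$ tensored with $R$, with differential deformed by discs weighted by $z^\beta$. It is $\Z$-graded.

\begin{theorem}[\cite{BC1,BC2}; see also \cite{Auroux,Sheridan} for (P2)]\label{pearl}
The complex $C(L;R)$ computes $HF^*(L,L;R)$, compatibly with products and with the closed--open map. Moreover:
\begin{itemize}
\item[(P1)] There is a chain map $\CO$ from the Morse complex of $N$, tensored with $R$, to $C(L;R)$. It induces a unital ring homomorphism on quantum cohomology. Modulo all the variables, it induces the restriction $H^*(N)\to H^*(L)$.
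\item[(P2)] Let $a\in H^2(N,L;\C)$ have image $\bar a\in H^2(N;\C)$. Then
\[
\CO(\bar a)=\pm\sum_{\MI(\beta)=2}a(\beta)\,n_\beta\,z^\beta\cdot1,
\]
where $n_\beta$ counts discs of class $\beta$ through a point of $L$.
\end{itemize}
All operations and homotopies are defined over $R$. Hence these statements persist when some of the variables are specialized.
\end{theorem}

\section{Resolutions of the diagonal}\label{sec:diag}

In this section, we define non-degeneracy and give a criterion for splitting off the diagonal. A collection of objects \emph{split-generates} $E$ if $E$ lies in the smallest triangulated subcategory containing them and closed under direct summands.

\subsection{Non-degeneracy}
\begin{defn}
A monotone manifold $X$ with a twisting is \emph{non-degenerate} if products split-generate $\Delta_X$ in $\cD(X^-\times X)$.
\end{defn}

\begin{prop}[cf.\ \cite{AS}]\label{consequences}
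If $X$ is non-degenerate, then conclusions (1)--(3) of Theorem \ref{main} hold for $X$. The second factors of the products in a resolution of $\Delta_X$ are split-generators.
\end{prop}

\begin{proof}
Finitely many products $\overline{L_i}\times L_i'$ split-generate $\Delta_X$. By (Q4), the diagonal bimodule is split-generated by the corresponding Yoneda bimodules, which is smoothness. Properness is part of (Q1). Tensoring with the Yoneda module of an object $N$ shows that the objects $CF(L_i,N)\otimes L_i'$ split-generate $N$.

The functor in (Q4) is fully faithful on products, hence on everything they split-generate. So it identifies $\Hom^*(\Delta_X,\Delta_X)=QH^*(X)$ with the endomorphisms of the diagonal bimodule, which form $HH^*$.
\end{proof}

\begin{lemma}\label{transport}
Let $\Lambda$ be a correspondence from $M$ to $X$. Suppose $M$ is either non-degenerate or Weinstein. Then products split-generate $P_\Lambda$.
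\end{lemma}

\begin{proof}
The functor $\Phi_{\overline\Lambda\times\Lambda}$ sends $\Delta_M$ to $P_\Lambda$, and it sends $\overline L\times L'$ to the product of $(L,\Lambda)$ and $(L',\Lambda)$. This proves the first case.

If $M$ is Weinstein, so is $M^-\times M$, and its cocores are the products of cocores of $M$. The diagonal is exact and conical, so these products generate it by (W2). Now use the functor given by (W1).
\end{proof}

\subsection{Splitting off the diagonal}
\begin{lemma}\label{cones}
Let $x$ be an even endomorphism of an object $E$ of $\cD(N)$. Then $E$ is split-generated by the objects $\Cone(x-a)$, where $a$ runs over the eigenvalues of $x$.
\end{lemma}

\begin{proof}
The endomorphism algebra is finite-dimensional, so $\prod_j(x-a_j)=0$ for some list of eigenvalues $a_j$. The cone of this product is $E\oplus E[1]$. By the octahedral axiom it is an iterated extension of the $\Cone(x-a_j)$.
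\end{proof}

Write $\Delta=\Delta_X$, and let $A=\hom(\Delta,\Delta)$ be its $A_\infty$ algebra of endomorphisms.

\begin{lemma}\label{split}
Let $P$ be a generalized brane in $X^-\times X$ of potential zero, and let $P'$ be a twisted complex built from $\Delta$. If the $A$-modules $\hom(\Delta,P')$ and $\hom(\Delta,P)$ are quasi-isomorphic, then $P'$ is a direct summand of $P$.
\end{lemma}

\begin{proof}
The Yoneda map
\[
\Hom(P',P)\to\Hom_{A}\big(\hom(\Delta,P'),\hom(\Delta,P)\big)
\]
is an isomorphism when $P'=\Delta$, hence for every twisted complex built from $\Delta$. So the quasi-isomorphism comes from a morphism $P'\to P$. Its cone $Q$ satisfies $\Hom^*(\Delta,Q)=0$.

The pairing in (Q1) defines a map $\Hom^*(K,\Delta)\to\Hom^*(\Delta,K)^\vee$ which is natural in $K$. By the five lemma it is an isomorphism for all twisted complexes $K$. Thus $\Hom^*(Q,\Delta)=0$, and so $\Hom^*(Q,P')=0$. The connecting morphism $Q\to P'[1]$ vanishes, and the triangle splits.
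\end{proof}

We will verify the hypothesis of Lemma \ref{split} by reducing modulo a quantum parameter.

\begin{lemma}\label{nakayama}
Let $\phi$ be a chain map between graded complexes of free $\C[q]$-modules which are bounded below, with $\deg q=2$. If $\phi$ is a quasi-isomorphism modulo $q$, then it is one modulo $q-a$ for every $a\in\C$.
\end{lemma}

\begin{proof}
Multiplication by $q$ is bijective on the cohomology of $\Cone(\phi)$. This cohomology is bounded below, so it vanishes. The long exact sequence for multiplication by $q-a$ gives the claim.
\end{proof}

\section{Application to symplectic quotients}\label{sec:quot}

In this section, we prove parts (1) and (2) of Theorem \ref{three} and apply them to linear quotients.

\begin{setup}\label{ham}
Let $G$ be a compact connected Lie group with maximal torus $T$. Let $Y$ be a monotone Hamiltonian $G$-manifold, or a unitary representation of $G$. Normalize the moment map $\mu$ so that the equivariant symplectic class is $c_1^G(Y)$. Assume that the moment map $\mu_T$ of $T$ is proper, that $T$ acts freely on $\mu_T^{-1}(0)$, and that $\mu^{-1}(0)$ is nonempty.
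\end{setup}

Every element of $G$ is conjugate into $T$, so $G$ acts freely on $\mu^{-1}(0)$. On both $Y\sslash T$ and $Y\sslash G$, the symplectic class and the first Chern class descend from $c_1^G(Y)$. These quotients are simply connected: by \cite{Li} when $Y$ is closed, and because they are Fano when $Y$ is linear. So they are monotone manifolds.

\subsection{Torus quotients}
Suppose that $G=T$ and that $Y$ is closed, with twisting $(t\omega,b)$. Put $Z=\mu^{-1}(0)$ and $X=Z/T$. The map $Z\to X^-\times Y$ embeds $Z$ as a Lagrangian $\Pi$, which is monotone by the normalization of $\mu$.

Since $Y$ is simply connected, $b$ has an equivariant lift, which descends to a class $b_X$. The bundle $TZ$ is the pullback of $TX$ plus a trivial bundle, so $\Pi$ is relatively spin for these backgrounds.

Choose a connection $\alpha$ on $Z\to X$. Given $\xi\in\check T=\Hom(\pi_1(T),\C^\times)$, choose $\eta\in\mathfrak t^*_\C$ with $\exp\eta=\xi$. The one-form $\langle\eta,\alpha\rangle$ makes $\Pi$ a correspondence $\Pi_\xi$ from $X$ to $Y$, with holonomy $\xi$ along the orbits. Here $X$ has background $b_X$, and its $B$-field is $t\omega_X$ corrected by the curvature of this one-form.

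\begin{theorem}\label{torus}
There is a finite set $S\subset\check T$ such that the objects $P_{\Pi_\xi}$, $\xi\in S$, split-generate $\Delta_Y$. If $X$ is non-degenerate for every twisting, then $Y$ is non-degenerate.
\end{theorem}

\begin{proof}
The geometric composition defining $P_{\Pi_\xi}$ is transverse and embedded. By (Q2), $P_{\Pi_\xi}$ is isomorphic to
\[
K_\xi=\{(p,gp):p\in Z,\ g\in T\}\cong Z\times T,
\]
with the local system $\xi$ along the second factor.

The moment correspondence $\{(g,\mu(p),p,gp)\}$ goes from $T^*T$ to $Y^-\times Y$. Let $\Phi$ be its functor from (W1). The composition with the cotangent fiber over the identity is $\Delta_Y$. The composition with the zero section is embedded, since $T$ acts freely on $Z$. As the local system on the zero section varies, it gives the branes $K_\xi$. Changing conventions for spin structures only multiplies $\xi$ by a fixed sign character.

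Let $E_0$ be the cotangent fiber. For $\xi_1,\dots,\xi_r\in\C^\times$, put
\[
E_i=\Cone(z_i-\xi_i:E_{i-1}\to E_{i-1}).
\]
By (W3), $E_r$ is a zero section with a local system. Apply Lemma \ref{cones} to the invertible endomorphism $\Phi(z_i)$ of $\Phi(E_{i-1})$. It shows that $\Phi(E_{i-1})$ is split-generated by the objects $\Phi(E_i)$ for finitely many values of $\xi_i$. By induction on $i$, finitely many $K_\xi$ split-generate $\Phi(E_0)=\Delta_Y$. The last assertion follows from Lemma \ref{transport}.
\end{proof}

For a toric manifold the quotient is a point, and we recover the following result of \cite{EL}.

\begin{corollary}\label{toric}
A monotone toric manifold is non-degenerate for every twisting $(t\omega,b)$. Its diagonal is split-generated by products of its monotone fiber with itself, with finitely many local systems.
\end{corollary}

\subsection{Nonabelian quotients}
Return to Setup \ref{ham}, and put
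\[
M=Y\sslash T,\qquad X=Y\sslash G,\qquad \Lambda=\mu^{-1}(0)/T .
\]
Then $\Lambda$ is a submanifold of $M$ and a $G/T$-bundle over $X$. It is Lagrangian in $M^-\times X$. It is simply connected, since $X$ and $G/T$ are, and hence it is monotone.

Each character $\chi$ of $T$ defines a line bundle $L_\chi$ on $M$. The vertical tangent bundle of $\Lambda\to X$ is the restriction of the sum of the $L_\chi$ over the positive roots. Let $b_\rho$ be the second Stiefel--Whitney class of that sum. The class $w_2(M)|_\Lambda$ is the pullback of $w_2(X)$. Therefore $\Lambda$ is a correspondence from $M$, twisted by $(t\omega_M,b_\rho)$, to $X$, twisted by $\tau_t$.

\begin{theorem}\label{nonabelian}
Let $n$ be the order of the Weyl group. Then $\Delta_X^{\oplus n}$ is a direct summand of $P_\Lambda$. If $M$ is non-degenerate, so is $X$.
\end{theorem}

\begin{proof}
By Borel's theorem, there are polynomials $e_1,\dots,e_n\in H^{\mathrm{even}}(M;\C)$ in the classes $c_1(L_\chi)$ which restrict to a basis of $H^*(G/T;\C)$. Represent them by Morse cocycles. Use the pearl complex over $\C[q]$ with weights $q^{\MI/2}$, and let $CM(X)$ be the Morse complex of $X$. Consider the chain map
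\[
\bigoplus_{i=1}^n CM(X)\otimes\C[q]\to C(\Lambda;\C[q]),\qquad (x_i)\mapsto\sum_i\CO(e_i\otimes x_i).
\]
By (P1), its reduction modulo $q$ induces the Leray--Hirsch isomorphism for $\Lambda\to X$. By Lemma \ref{nakayama}, it is a quasi-isomorphism at $q=e^t$.

Since $\CO$ is multiplicative, $HF^*(\Lambda,\Lambda)$ is therefore a free $QH^*(X)$-module with basis $\CO(e_i\otimes1)$. By (Q3), the $A$-module $\hom(\Delta_X,P_\Lambda)$ has free cohomology with an even basis of $n$ elements. So it is quasi-isomorphic to $A^{\oplus n}$. Apply Lemmas \ref{split} and \ref{transport}.
\end{proof}

\subsection{Linear quotients}
When $Y=V$ is a representation, $V\sslash T$ is a monotone toric manifold. Corollary \ref{toric} and Theorem \ref{nonabelian} give the following.

\begin{corollary}\label{linear}
Under the hypotheses of Theorem \ref{main}, the quotient $V\sslash G$ is non-degenerate for every twisting $\tau_t$.
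\end{corollary}

\begin{example}
Let $V$ be the space of representations of an acyclic quiver with dimension vector $d$, and let $G=\prod U(d_i)/U(1)$. Let $\theta$ be the canonical stability. Assume that $\theta(e)\neq0$ for all dimension vectors $0<e<d$, as in \cite{FRS}.

Acyclicity makes $\mu_T$ proper. A point of $\mu_T^{-1}(0)$ with a nontrivial stabilizer in $T$ would decompose into two coordinate subrepresentations, each with $\theta=0$. This is excluded, so Corollary \ref{linear} applies. The generalized Kronecker quivers give examples of Picard rank one, including the Grassmannians.
\end{example}

\section{Application to Fano hypersurfaces}\label{sec:hyp}

In this section, we show that non-degeneracy passes to Fano hypersurfaces. We first construct the correspondence and control its holomorphic discs. We then compute its Floer cohomology and deduce generation.

\begin{setup}\label{hyp}
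Let $Y$ be a Fano manifold of dimension at least two, with a K\"ahler form $\omega$ in the class $c_1(Y)$. Let $D\subset Y$ be a smooth hypersurface with $[D]=\kappa\,c_1(Y)$, where $0<\kappa<1$. Put
\[
\omega_D=(1-\kappa)\,\omega|_D,\qquad \nu=[D]|_D\in H^2(D).
\]
By adjunction, $(D,\omega_D)$ is a monotone Fano manifold. Fix $t\in\C$, and give $D$ the twisting $\tau_t$.
\end{setup}

\subsection{The circle bundle correspondence}
By Biran's decomposition \cite{Biran}, the complement in $Y$ of a compact skeleton is a standard symplectic disc bundle $\pi$ over $D$. Let $h\in[0,1/\kappa)$ be the moment map of the fiberwise rotation. Then $D=\{h=0\}$, and
\begin{equation}\label{normalform}
\omega=(1-\kappa h)\,\pi^*(\omega|_D)+dh\wedge\alpha,\qquad d\alpha=-\kappa\,\pi^*(\omega|_D),
\end{equation}
where $\alpha$ is a connection form with integral one over each circle.

The complement $Y\setminus D$ is Stein, and its Liouville form is $(h-1/\kappa)\alpha$ on the disc bundle. Fix a small $\delta>0$, and let $W$ be the completion of $Y\setminus\{h<\delta\}$. After a small deformation near the skeleton, $W$ is Weinstein with properly embedded cocores.

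Since $1<1/\kappa$, we can define
\[
\Gamma=\{h=1\}.
\]
By \eqref{normalform}, $\omega|_\Gamma=\pi^*\omega_D$. Thus $\Gamma$ is a Lagrangian in both $Y^-\times D$ and $W^-\times D$.

The group $\pi_1(\Gamma)$ is generated by a fiber, and it is finite because $\nu\neq0$. It surjects onto $\pi_1(W)$, since $W$ is Stein of complex dimension at least two. The class $c_1(W)$ is torsion. So $W$ is one of the Liouville manifolds allowed in Section \ref{sec:floer}.

The group $\pi_2(Y^-\times D,\Gamma)$ is generated by spheres and by the fiber disc, which has area one and Maslov index two. Hence $\Gamma$ is monotone. The normal bundle of $D$ is trivial over $\Gamma$, so $w_2(\Gamma)=w_2(Y)|_\Gamma$. This is the relative spin condition for zero backgrounds on $Y$ and $D$.

Let $\theta$ be a Thom form of $D$ supported in $\{h<\delta\}$.

\begin{defn}
For $y\in\C^\times$, let $\Gamma_y$ be $\Gamma$ with the trivial line bundle, as a correspondence from $Y$ to $D$, where $Y$ has the twisting $(t\omega+(\log y)\theta,0)$. Let $\Gamma_0$ be $\Gamma$ as a correspondence from $W$, with the exact $B$-field $t\omega$, to $D$.
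\end{defn}

Up to an exact form, the twisting of $Y$ used here is $\tau_{t+\kappa\log y}$.

A holomorphic disc in $Y^-\times D$ for a product structure gives, after reflecting the domain of its first component, a pair $u=(u_Y,u_D)$ of holomorphic discs in $Y$ and $D$. With this orientation, define integers
\[
k(u)=u_Y\cdot D,\qquad l(u)=\tfrac12\MI(u)-k(u).
\]
They depend only on the class of $u$, and they are defined for spheres too. The weight of a disc on $\Gamma_y$ is $e^{t(k+l)}y^k$.

Choose a compatible almost complex structure on $Y$ which is standard on $\{h\leq1+\delta\}$. This means that it lifts the structure of $D$ to $\ker\alpha$ and is rotation invariant on the fibers. Let $J_0$ be the resulting product structure on $Y^-\times D$.

\begin{lemma}\label{positive}
Every $J_0$-holomorphic disc or sphere has $k,l\geq0$. Those with $l=0$ have $u_D$ constant and $u_Y$ contained in one fiber of $\{h\leq1\}\to D$. Exactly one disc with $(k,l)=(1,0)$ passes through each point of $\Gamma$, and it is regular.
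\end{lemma}

\begin{proof}
For a nonconstant sphere, $k\geq0$ because $D$ is ample, and $l>0$ because $\kappa<1$. For a disc, $k\geq0$ by positivity of intersections.

Choose a smooth function $\chi$ on $[0,1+\delta]$ with $\chi=1$ on $[0,1]$, $\chi'>0$ on $(1,1+\delta]$, and $\chi(h)=h$ near $1+\delta$. Define a closed form on $Y$ by
\[
\omega'=(1-\kappa\chi(h))\,\pi^*(\omega|_D)+\chi'(h)\,dh\wedge\alpha
\]
on $\{h\leq1+\delta\}$, and by $\omega'=\omega$ elsewhere. It equals $\pi^*\omega_D$ on $\{h\leq1\}$, and it tames the almost complex structure off that set.

Away from $D$ we have $\omega-\omega'=d\big((h-\chi(h))\alpha\big)$. The function $h-\chi(h)$ equals $-1$ on $D$ and vanishes on $\Gamma$. By Stokes' theorem, $\int u_Y^*(\omega-\omega')=k(u)$. Monotonicity now gives
\[
l(u)=\int u_Y^*\omega'+\int u_D^*\omega_D\geq0 .
\]
If equality holds, then $u_D$ is constant, $u_Y$ stays in $\{h\leq1\}$, and $\pi\circ u_Y$ is constant.

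When also $k=1$, the map $u_Y$ is an isomorphism onto a fiber disc. Its linearized operator has a vertical part, which is a line bundle problem of Maslov index two. The horizontal part doubles to a trivial bundle on $\bP^1$. Both are surjective.
\end{proof}

\subsection{Floer cohomology of the correspondence}
From now on, all almost complex structures make $D\subset Y$, or $D\times D\subset Y^-\times D$, a complex hypersurface. This does not obstruct transversality, as in \cite{Sheridan}. Indeed, no curve with boundary on $\Gamma$ lies in the hypersurface, and a regular sphere in the hypersurface is regular in the ambient manifold because its normal bundle has nonnegative degree.

Thus $k\geq0$ for all curves we count. We may treat $y$ as an indeterminate and define $HF^*(\Gamma,\Gamma;\C[y])$.

\begin{prop}\label{gysin}
The map
\[
QH^*(D)\to HF^*(\Gamma,\Gamma;\C[y]),\qquad x\mapsto\CO(1\otimes x),
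\]
is an isomorphism. Under it, $y$ corresponds to $f=\pm e^{-t}\nu+c$ for some $c\in\C$.
\end{prop}

\begin{proof}
Take a generic structure close to $J_0$. The pearl complex and its operations involve only classes of bounded Maslov index. By Gromov compactness and Lemma \ref{positive}, these have $k,l\geq0$. So we have a graded pearl complex $C$ over $\C[s,q]$, with weights $s^kq^l$ and $\deg s=\deg q=2$. The complex in the statement is obtained by setting $q=e^t$ and $s=e^ty$.

The class $1\otimes\nu$ lifts to a relative class $a$, using $\alpha$ to trivialize it on $\Gamma$. The value of $a$ on the fiber disc is $\pm1$. A Maslov two disc has $(k,l)=(1,0)$ or $(0,1)$, and the first type has count $\pm1$ by Lemma \ref{positive}. By (P2),
\begin{equation}\label{euler}
\CO(1\otimes\nu)=(\pm s+c'q)\cdot1
\end{equation}
for some constant $c'$.

Put $H=H^*(C/qC)$. Spheres in the factor $D$ have $l>0$, so setting $q=0$ gives a ring homomorphism
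\[
\phi:H^*(D)\to H
\]
from ordinary cohomology. We claim that $\phi$ is bijective. Let $s$ act on $H^*(D)$ by $\pm\nu\cup$, with the sign from \eqref{euler}. Then $\phi$ is a map of graded $\C[s]$-modules. Since $\nu$ is nilpotent and $H$ is a unital algebra, $s$ acts nilpotently on $H$. As $H$ is finitely generated over $\C[s]$, it is finite-dimensional.

The complex $C/(s,q)C$ is the Morse complex of $\Gamma$. The long exact sequence for multiplication by $s$, and the classical Gysin sequence, give
\begin{gather}
0\to H/sH\to H^*(\Gamma)\to\ker(s|H)[-1]\to0,\label{les1}\\
0\to H^*(D)/sH^*(D)\xrightarrow{\pi^*}H^*(\Gamma)\to\ker(s|H^*(D))[-1]\to0.\label{les2}
\end{gather}
An endomorphism of a finite-dimensional space has kernel and cokernel of equal dimension. So both spaces on the left have dimension $\frac12\dim H^*(\Gamma)$.

By (P1), the composite
\[
H^*(D)/sH^*(D)\xrightarrow{\ \phi\ }H/sH\to H^*(\Gamma)
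\]
is $\pi^*$, which is injective. Therefore $\phi$ induces an isomorphism of the cokernels of $s$. Since $s$ is nilpotent, $\phi$ is surjective.

Comparing \eqref{les1} with \eqref{les2}, the two kernels of $s$ also have the same graded dimension. For a finite-dimensional graded $\C[s]$-module $E$, the Poincar\'e polynomials in a variable $v$ satisfy
\[
(1-v^2)\,p(E)=p(E/sE)-v^2\,p(\ker s).
\]
Hence $H$ and $H^*(D)$ have the same dimension, which proves the claim.

Now apply Lemma \ref{nakayama} to the chain map $CM(D)\otimes\C[q]\to C$ given by $x\mapsto\CO(1\otimes x)$. It is a quasi-isomorphism at $q=e^t$. The formula for $f$ follows from \eqref{euler}.
\end{proof}

\subsection{Generation}
\begin{theorem}\label{hypersurface}
In Setup \ref{hyp}, let $f\in QH^*(D)$ be the class in Proposition \ref{gysin}. For every $a\in\C$, the object $\Cone(f-a:\Delta_D\to\Delta_D)$ is a direct summand of $P_{\Gamma_a}$. Consequently the objects $P_{\Gamma_a}$, with $a$ an eigenvalue of $f$, split-generate $\Delta_D$.
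\end{theorem}

\begin{proof}
Put $A=\hom(\Delta_D,\Delta_D)$. We first fit the $A$-modules $\hom(\Delta_D,P_{\Gamma_a})$ into one polynomial family.

The quilts defining these modules have a patch in $Y^-\times Y$ with one side on $\Delta_Y$. Unfold it to a single patch in $Y$, with both sides on seams labelled by $\Gamma$. On this patch, choose almost complex structures which make $D$ complex and are of contact type along $\{h=\delta\}$. Choose the Hamiltonian perturbations small and supported in $\{h>\delta\}$.

The boundary and the asymptotic chords of the patch then lie in $\{h>\delta\}$. Its intersection number $k$ with $D$ is well defined, nonnegative, and additive under gluing. Weight each quilt by $y^k$, in addition to the weight given by $t$. The disc bubbles at the two seams cancel identically in $y$, because $\overline\Gamma$ and $\Gamma$ have opposite potentials. We obtain an $A$-module $\cM$ which is free over $\C[y]$, and whose operations are $\C[y]$-linear.

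For every $a\in\C$,
\begin{equation}\label{fibre}
\cM/(y-a)\cM=\hom(\Delta_D,P_{\Gamma_a}).
\end{equation}
For $a\neq0$, this holds because the $B$-field $(\log a)\theta$ contributes the factor $a^k$. For $a=0$, only quilts with $k=0$ are counted. Their $Y$-patches miss $D$, so they avoid $\{h<\delta\}$ by the integrated maximum principle \cite{AbS}. The same principle confines the corresponding patches in $W$. The two counts therefore agree.

By the unfolding in (Q3), which preserves $k$, the cohomology of $\cM$ is $HF^*(\Gamma,\Gamma;\C[y])$. Proposition \ref{gysin} says that this is free of rank one over $H^*(A)=QH^*(D)$. Its generator defines a quasi-isomorphism of $A$-modules $A\to\cM$. Under it, the endomorphism $y$ of $\cM$ becomes multiplication by $f$.

Since $\cM$ is free over $\C[y]$, the left side of \eqref{fibre} is quasi-isomorphic to the cone of $y-a$ on $\cM$. Hence
\[
\hom(\Delta_D,P_{\Gamma_a})\simeq\hom\big(\Delta_D,\Cone(f-a)\big)
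\]
as $A$-modules. Lemma \ref{split} gives the first assertion, and Lemma \ref{cones} gives the second.
\end{proof}

\begin{corollary}\label{descent}
In Setup \ref{hyp}, if $Y$ is non-degenerate for every twisting $\tau_t$, then so is $D$.
\end{corollary}

\begin{proof}
For $a\neq0$, the source of $\Gamma_a$ is $Y$, with a twisting equivalent to $\tau_{t+\kappa\log a}$. For $a=0$, the source is the Weinstein manifold $W$. In both cases Lemma \ref{transport} shows that products split-generate $P_{\Gamma_a}$. Apply Theorem \ref{hypersurface}.
\end{proof}

\begin{example}
Suppose that $\dim D\geq2$, that $c_1(Y)=\iota H$ and $[D]=dH$ for an integral class $H$, and that $\iota-d\geq2$. Then $l$ is always divisible by $\iota-d$, so $c=0$ in Proposition \ref{gysin}. The summand of $\Delta_D$ on which $c_1(D)$ acts nilpotently is therefore a summand of an iterated cone of products of cocores of $Y\setminus D$, transported by $\Gamma_0$. This needs no hypothesis on the Fukaya category of $Y$. For the quadric it gives the description in Example \ref{quadric}.
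\end{example}

\subsection{Proof of Theorem \ref{main}}\label{proofmain}
The monotone symplectic manifold $X$ is unchanged by a small deformation of the hypersurfaces, by Moser's theorem. By Bertini's theorem, we may therefore assume that
\[
Y_0=V\sslash G,\qquad Y_j=H_1\cap\dots\cap H_j\quad(1\leq j\leq m)
\]
are all smooth. By adjunction,
\[
c_1(Y_j)=(1-\kappa_1-\dots-\kappa_j)\,c_1(Y_0)|_{Y_j}.
\]
So $Y_j\subset Y_{j-1}$ satisfies Setup \ref{hyp}, with
\[
\kappa=\frac{\kappa_j}{1-\kappa_1-\dots-\kappa_{j-1}}<1 .
\]

By Corollary \ref{linear}, $Y_0$ is non-degenerate for every twisting $\tau_t$. By Corollary \ref{descent} and induction, so is $X=Y_m$. Proposition \ref{consequences} gives conclusions (1)--(3).

The proof also identifies the generators. Write $\Gamma^{(j)}$ for the circle bundle over $Y_j$. Then $\cF^\#(X)$ is split-generated by finitely many sequences of the forms
\[
(L,\Lambda,\Gamma^{(1)},\dots,\Gamma^{(m)})
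\qquad\text{and}\qquad
(C,\Gamma^{(j)},\dots,\Gamma^{(m)}),
\]
with the intermediate twistings specified above. Here $L$ is the monotone fiber of $V\sslash T$ with a local system, and $C$ is a cocore of $Y_{j-1}\setminus Y_j$. \qed

\end{document}
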